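\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bU}{\mathbb U}
\newcommand{\bG}{\mathbb G}
\newcommand{\co}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\tR}{\widetilde{\mathcal R}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bpi}{\overline{\pi}}
\newcommand{\brho}{\overline{\rho}}
\newcommand{\hPi}{\widehat{\Pi}}
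\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{$\cL$-invariants, classicality and local-global compatibility for $\GL_2/F$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $F$ be a totally real field with one place $\wp$ above an odd prime $p$, and let $\rho$ be a two-dimensional Galois representation occurring in the completed cohomology of a quaternion Shimura curve over $F$. If $\rho$ is semi-stable non-crystalline at $\wp$ and comes from a Hilbert eigenform, Ding showed that completed cohomology detects its Fontaine--Mazur $\cL$-invariants. Under the Taylor--Wiles condition, we remove the assumption that $\rho$ comes from an eigenform. To do so we prove a modularity lifting theorem for $\GL_2$ over totally real fields, in all regular weights and with no condition on the decomposition of $p$. The new ingredient is a finiteness property of the trianguline variety over weight space.
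\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Fix a totally real field $F$ with a single place $\wp$ above $p$, and a quaternion algebra $B$ over $F$ which splits at $\wp$ and at exactly one real place. For a small tame level $K^p$, write $\widetilde H^1(K^p,E)$ for the completed cohomology of the associated Shimura curves, with coefficients in a large finite extension $E$ of $\Q_p$. A continuous representation $\rho:\Gal_F\to\GL_2(E)$, unramified at the good places, defines a system $\lambda_\rho$ of eigenvalues for the spherical Hecke algebra $\mathcal H^p$. It thus defines a unitary Banach representation of $\GL_2(F_\wp)$,
\[
\hPi(\rho):=\Hom_{\Gal_F}\big(\rho,\widetilde H^1(K^p,E)^{\mathcal H^p=\lambda_\rho}\big).
\]

Suppose that $\rho_\wp:=\rho|_{\Gal_{F_\wp}}$ is semi-stable non-crystalline and \emph{regular} (the two Hodge--Tate weights are distinct at each embedding). Suppose also that it is \emph{non-critical} (no Hodge line is the kernel of the monodromy operator). It then has one Fontaine--Mazur $\cL$-invariant for each embedding of $F_\wp$. Schraen \cite[\S4.2]{Sch} built from these a locally $\Q_p$-analytic representation $\Sigma(\rho_\wp)$ which determines $\rho_\wp$. Extending work of Breuil \cite{Br} over $\Q$, Ding \cite[Thm.~0.1]{Di1} proved that $\Sigma(\rho_\wp)$ embeds in $\hPi(\rho)$, provided that $\brho$ is absolutely irreducible and that
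\begin{equation}\label{cl}\tag{cl}
\text{$\rho$ occurs in the \'etale cohomology of some algebraic local system at a finite level $K^pK_p$.}
\end{equation}
Later work treats critical $\rho_\wp$ \cite{Di2} and other groups \cite{GR}, and again starts from a classical automorphic form. The conclusion, however, involves only $\rho_\wp$ and $\hPi(\rho)$, and the condition it obviously requires is $\hPi(\rho)\neq0$. Our main result is that this condition suffices.

\begin{theorem}[cf. Thm.~\ref{thm:lg}]\label{thm:A}
Assume that $p>2$ and that $\brho(\Gal_{F(\zeta_p)})$ is adequate. Let $\rho_\wp$ be regular, semi-stable non-crystalline and non-critical. If $\hPi(\rho)\neq 0$, there is a continuous $\GL_2(F_\wp)$-equivariant injection
\[
\Sigma(\rho_\wp)\hookrightarrow\hPi(\rho)_{\Q_p\text{-}\mathrm{an}}.
\]
\end{theorem}

For $p\geq7$, adequate simply means absolutely irreducible; see \cite[Prop.~A.2.1]{BLGG} for $p=3,5$. We do not reprove the comparison of $\cL$-invariants in \cite{Di1}. What we show is that (\ref{cl}) holds automatically, by means of the following case of the Fontaine--Mazur conjecture.

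\begin{theorem}[cf. \S\ref{sec:mod}]\label{thm:B}
Let $p>2$, let $F$ be any totally real field, and let $\rho:\Gal_F\to\GL_2(\overline\Q_p)$ be continuous, unramified almost everywhere, and regular de Rham at all places above $p$. If $\brho$ is modular and $\brho(\Gal_{F(\zeta_p)})$ is adequate, then $\rho$ is attached to a cuspidal Hilbert eigenform.
\end{theorem}

Theorems of this kind are known when $p$ splits completely in $F$, through the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$ (\cite{Ki3}, \cite{Tu}). For general $F$ they are known when $\rho$ is ordinary, potentially Barsotti--Tate or potentially diagonalizable (\cite{Ki2}, \cite{GK}, \cite{BLGGT}). None of these cases covers Theorem \ref{thm:A} if $F\neq\Q$ and the weight is not parallel of weight two. There are also geometric classicality theorems following Pan \cite{Pan}. Qiu and Su \cite{QS} prove one for unitary Shimura curves, assuming that the eigenspace has vectors which are locally algebraic at all embeddings but one. See also \cite{Ji} for parallel weights, and \cite{Ma} for certain cases over $\Q_{p^2}$.

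We now outline the proof. Breuil, Hellmann and Schraen \cite{BHS1} showed that the patched eigenvariety is, up to auxiliary factors, a union of irreducible components of the local trianguline variety $X$. They related modularity lifting to the question of which components occur. We prove that in dimension two they all do.

The difficulty is that a component not known to be automorphic carries no compact operator, so it might lie over a small part of weight space. The first key point excludes this. Let $L/\Q_p$ have degree $d$, let $\cW$ be the space of characters of $(\co_L^\times)^2$, and let $\bU$ be the open unit disc.

\begin{theorem}[cf. Thm.~\ref{thm:finite}]
There are $d+4$ elements $f_i$ of the framed deformation ring such that the morphism
\[
X\longrightarrow\bU^{d+4}\times\cW\times\bG_m,\qquad (r,\delta)\longmapsto\big((f_i(r))_i,\ \delta|_{(\co_L^\times)^2},\ \delta_1(\varpi)^{-1}\big)
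\]
is finite.
\end{theorem}

This comes from a bound on the reductions modulo $p$ of all Galois lattices in the \'etale fibres of a family of $(\varphi,\Gamma)$-modules (Thm.~\ref{thm:bound}). The bound is uniform in the coefficient field. Its proof uses a non-linear form of the decompletion of Cherbonnier--Colmez \cite{CC}, together with projections like those of \cite[\S2.2]{Ke}.

Each component of $X$ therefore lies over a Fredholm hypersurface with integral coefficients, as in \cite{CM}. The second key point is an induction on the slope. One can move inside a component to a point of weight two, raising the slope by as little as one likes. That point is either potentially Barsotti--Tate, hence automorphic, or has a companion point whose slope is smaller by at least one. Travelling to weight two near the boundary of weight space, and carrying automorphy along components, are ideas found in \cite{JN}, \cite{NT} and \cite{Bel}.

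We do not treat $p=2$ or inadequate residual images, which \cite{Di1} allows under (\ref{cl}). These restrictions enter only through the global results quoted in \S\ref{sec:patch} and \S\ref{sec:mod}.

\section{Notations and preliminaries}
Let $L/\Q_p$ be finite of degree $d$, with uniformizer $\varpi$ and set of embeddings $\Sigma_L$. Let $\mathrm{val}$ be the valuation with $\mathrm{val}(\varpi)=1$. The coefficient field $E$ has uniformizer $\varpi_E$ and residue field $k_E$, and is enlarged whenever convenient. The Artin map sends uniformizers to geometric Frobenius elements. The cyclotomic character $\varepsilon$ has weight $\wt_\sigma(\varepsilon)=1$ for all $\sigma\in\Sigma_L$.

\subsection*{Period rings}
Put $L_\infty=L(\mu_{p^\infty})$, $H=\Gal_{L_\infty}$ and $\Gamma=\Gal(L_\infty/L)$. Let $k'$ be the residue field of $L_\infty$ and $L'=W(k')[1/p]$; we assume that $L'$ embeds in $E$. Let $C$ be the tilt of $\mathbb C_p$ and $\xi=(1,\zeta_p,\dots)\in C$, with $|\xi-1|=p^{-1}$. Let $\mathbf E=k'((\bpi))\subset C$ be the field of norms and $\mathbf A\subset W(C)$ its usual Cohen ring.

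For $t>0$ and $x=\sum p^n[x_n]$ put $|x|_t=\sup_n p^{-n}|x_n|^t$. We call $x$ \emph{overconvergent} if this is finite for some $t$. For an interval $I$, let $\tR^I$ be the completion of $W(\co_C)[1/p,1/[\bpi]]$ for the norms $|\cdot|_t$, $t\in I$. The following facts are standard (\cite{CC}, \cite{Ber}, \cite[\S2]{Ke}, \cite[\S1.4]{FF}).
\begin{itemize}
\item[(R1)] The norms are multiplicative and $\Gal_L$-invariant, $|\varphi(x)|_{t/p}=|x|_t$, and $\log|x|_t$ is convex in $t$. Let $x\in W(C)$ be overconvergent, with reduction $\overline x\in C$. Then $\limsup_{t\to0}|x|_t\leq1$, and $|x|_t=|\overline x|^t$ for small $t$ if $\overline x\neq0$. By convexity, $|\overline x|^t\leq|x|_t$ whenever $x$ extends to $\tR^{(0,t]}$.
\item[(R2)] There is an overconvergent lift $\pi\in\mathbf A$ of $\bpi$, and $|\pi-[\bpi]|_t\leq p^{-1/2}|\bpi|^t$ for small $t$. For $I$ near $0$ let $\cR^I$ be the closure of $L'[\pi^{\pm1}]$ in $\tR^I$. An element of $\mathbf A$ with $|x|_t<\infty$ lies in $\cR^{(0,t)}$. The Robba ring is $\cR=\bigcup_t\cR^{(0,t]}$.
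\item[(R3)] Let $E'/E$ be finite and $\iota:L'\hookrightarrow E'$. With the tensor product norm, $\Lambda_t:=\tR^{[t,t]}\otimes_{L',\iota}E'$ is a finite product of rings with multiplicative norms, permuted transitively by $H$. Each of these norms induces the Gauss norm on $\cR^{[t,t]}\otimes_{L',\iota}E'$.
\end{itemize}
We write $K_t$ for the fraction field of $\cR^{[t,t]}\otimes_{L',\iota}E'$, with its Gauss norm. Frobenius gives an isometry $K_t\to K_{t/p}$, where $\iota$ is replaced by $\iota\varphi^{-1}$ in the target. We leave $\iota$ out of the notation.

Call $\gamma\in\Gamma\setminus\{1\}$ \emph{small} if it acts trivially on $k'$ and $|\gamma(\bpi)/\bpi-1|<p^{-p^{n-1}}$, where $n=v_p(\varepsilon(\gamma)-1)\geq2$. Since $|\gamma(\xi)-\xi|=p^{-p^n}$ and $\mathbf E$ is finite separable over $\F_p((\xi-1))$, every $\gamma\neq1$ close enough to $1$ is small.

\begin{lemma}\label{lem:est}
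Let $\gamma$ be small. There is $c>0$ such that, with $C_t:=p^{ct}$, the following hold for all sufficiently small $t$. Neither $c$ nor the range of $t$ depends on $E'$.
\begin{enumerate}
\item There are elements $b_j\in\co_C$ and $\mathbf A$-linear maps $\ell_j:W(C)\to\mathbf A$, independent of $t$, such that $\overline x=\sum_jb_j\overline{\ell_j(x)}$ and $|\ell_j(x)|_t\leq C_t|x|_t$. In particular the $\ell_j$ induce $\cR^I$-linear maps $\tR^I\to\cR^I$.
\item $|(\gamma-1)z|\leq p^{-t}|z|$ for $z\in K_t$.
\item There is a $\gamma$-stable decomposition $K_{t/p}=\varphi(K_t)\oplus K'$ whose projections have norm at most $C_t$, and $|z|\leq C_t|(\gamma-1)z|$ for $z\in K'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $(b_j)$ lift a $k'$-basis of $\co_C/\bpi$. Each $\overline x\in C$ is uniquely $\sum a_jb_j$ with $a_j\in\mathbf E$ tending to $0$, and $|a_j|\leq|\bpi|^{-1}|\overline x|$. By d\'evissage, each $x\in W(C)$ is uniquely $\sum\ell_j(x)[b_j]$ with $\ell_j(x)\in\mathbf A$ tending weakly to $0$. The $\ell_j$ are $\mathbf A$-linear.

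For $a=\sum c_i\bpi^i\in\mathbf E$ put $\widetilde a=\sum[c_i]\pi^i$. Since Witt addition is homogeneous, $|[y+z]-[y]-[z]|_t\leq p^{-1}\max(|y|,|z|)^t$. Together with (R2) this gives $|\widetilde a-[a]|_t\leq p^{-1/2}|a|^t$. Hence, for small $t$,
\[
\Big|[\overline x]-\sum\widetilde a_j[b_j]\Big|_t\leq p^{-1/2}|\bpi|^{-t}|\overline x|^t\leq|x|_t.
\]
So $x-\sum\widetilde a_j[b_j]$ is divisible by $p$ and has norm at most $|x|_t$. Iterating, we get $|\ell_j(x)|_t\leq|\bpi|^{-t}|x|_t$.

(2) For small $t$ we have $\theta:=|\gamma(\pi)/\pi-1|_t<p^{-p^{n-1}t}$, by (R1). The inequality $|(\gamma-1)z|\leq\theta|z|$ holds for Laurent series in $\pi$, hence for their quotients.

(3) The argument of (1), applied to the basis $(\xi^i)_{0\leq i<p}$ of $\mathbf E$ over $\varphi(\mathbf E)$, shows that each $z\in\cR^{[t/p,t/p]}$ is uniquely $\sum_{i=0}^{p-1}[\xi]^i\varphi(z_i)$, with $|z_i|_t\leq p^{c't}|z|_{t/p}$ for a constant $c'$. This persists after tensoring with $E'$. It also persists for the fraction fields, since a domain which is finite over a field is a field.

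Let $K'$ be defined by $z_0=0$, and put $a=(\varepsilon(\gamma)-1)/p$. The $i$-th coordinate of $(\gamma-1)z$ is $[\xi]^{ia}\gamma(z_i)-z_i$. For $0<i<p$ and small $t$ we have $|[\xi]^{ia}-1|_t=p^{-p^{n-1}t}>\theta$, so this coordinate has norm $p^{-p^{n-1}t}|z_i|$. The last assertion follows.
\end{proof}

\subsection*{The trianguline variety}
Fix a continuous $\overline r:\Gal_L\to\GL_2(k_E)$. Let $(R,\fm_R)$ be its universal framed deformation ring and $\fX$ the rigid generic fibre. Let $\cT$ be the space of characters $\delta=(\delta_1,\delta_2)$ of $(L^\times)^2$. We call $\delta$ a \emph{parameter} of $r$ if $D_{\rm rig}(r)$ is an extension of $\cR(\delta_2)$ by $\cR(\delta_1)$; the coefficients are understood.

By \cite[Prop.~6.2.8]{KPX}, $H^0(\cR(\eta))$ vanishes unless $\eta=\prod\sigma^{-k_\sigma}$ with all $k_\sigma\geq0$, and $H^2(\cR(\eta))$ vanishes unless $\eta=\varepsilon\prod\sigma^{k_\sigma}$ with all $k_\sigma\geq0$. In these exceptional cases the dimension is one. In an affinoid family, cohomology is computed by a perfect complex in degrees $[0,2]$, compatibly with base change \cite[Thms.~4.4.3, 4.4.5]{KPX}. Call $\delta$ \emph{regular} if $H^0$ and $H^2$ vanish for $\eta=(\delta_1/\delta_2)^{\pm1}$.

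Let $U=U(\overline r)\subset\fX\times\cT$ be the set of $(r,\delta)$ with $\delta$ a regular parameter of $r$. Let $X=X(\overline r)$ be its reduced Zariski closure. We use three facts.
\begin{itemize}
\item[(T1)] $X$ is equidimensional of dimension $3d+4$, and $U$ is smooth, Zariski open and dense in $X$ \cite[Thm.~2.6]{BHS1}.
\item[(T2)] If $(r,\delta)\in X$, the $\sigma$-Sen weights of $r$ are $\wt_\sigma\delta_1$ and $\wt_\sigma\delta_2$. Moreover $r$ has a parameter $(\delta_1\prod\sigma^{-k_\sigma},\delta_2\prod\sigma^{k_\sigma})$ with integers $k_\sigma\geq0$ (\cite[Prop.~2.9]{BHS1}, \cite[Thm.~6.3.13]{KPX}).
\item[(T3)] $X$ is normal at $(r,\delta)$ if $\delta$ is locally algebraic, $\wt_\sigma\delta_1\neq\wt_\sigma\delta_2$ for all $\sigma$, and neither $\delta_1/\delta_2$ nor $\varepsilon^{\pm1}\delta_1/\delta_2$ is algebraic \cite[Cor.~3.7.10]{BHS3}.
\end{itemize}
On $X$ we have $\delta_1\delta_2=\det r$, and the \emph{slope} $\mathrm{val}(\delta_1(\varpi))$ is non-negative. Both statements hold on $U$, the second because $D_{\rm rig}(r)$ is \'etale, and they extend to $X$ by density.

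\section{Lattices in families of $(\varphi,\Gamma)$-modules}
\subsection{A uniform bound}
For a finite $\F_p[\Gal_L]$-module $M$, put $D(M)=(\mathbf E^{\rm sep}\otimes_{\F_p}M)^H$, so that $C\otimes_{\mathbf E}D(M)=C\otimes_{\F_p}M$. We give this space the norm with unit ball $\co_C\otimes M$, and write $D^+(M)$ for the unit ball of $D(M)$. For any $k'[[\bpi]]$-lattice $\fM$ of $D(M)$ we have $\co_C\fM\cap D(M)=\fM$.

\begin{definition}
Let $m\geq0$ and let $\gamma$ be small. We say that $M$ has level $(m,\gamma)$ if $D(M)$ contains a lattice $\fM$ such that
\[
\bpi^m(\co_C\otimes M)\subset\co_C\fM\subset\co_C\otimes M,\qquad(\gamma-1)\fM\subset\bpi\fM.
\]
\end{definition}
This property passes to finite direct sums, to submodules (intersect the lattice) and to quotients (take its image).

\begin{theorem}\label{thm:bound}
Let $A$ be an affinoid $E$-algebra and $D$ a $(\varphi,\Gamma)$-module of rank $2$ over $\cR_A$. There is a pair $(m,\gamma)$ with the following property. Let $E'/E$ be finite, let $x:A\to E'$ be a point such that $D_x\cong D_{\rm rig}(V)$ for a Galois representation $V$, and let $T\subset V$ be a $\Gal_L$-stable $\co_{E'}$-lattice. Then $T/pT$ has level $(m,\gamma)$.
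\end{theorem}
\begin{proof}
The module $D$, with its actions of $\varphi$ and $\Gamma$, descends to some interval $(0,t_0]$ \cite[\S2.2]{KPX}. Choose generators $m_i$ of the finite Banach module $D^{[t_0,t_0]}$. By continuity, there is a small $\gamma$ such that each $(\gamma-1)m_i$ is a combination of the $m_j$ with coefficients of norm at most $1/p$. Next fix $t_1\leq1$ of the form $t_0/p^k$, such that Lemma \ref{lem:est} holds on a neighbourhood of $(0,t_1]$ and $C_{t_1}^3<p$. These choices do not depend on $(x,T)$.

Let $t\in\{t_1,t_1/p,\dots\}$. For each $\iota$ put $D_t=K_t\otimes D_x^{[t,t]}$, a plane over $K_t$. It has a basis $e_1,e_2$ such that
\begin{equation}\label{eq:small}
\text{the matrix of $\gamma$ in the basis $e_1,e_2$ differs from $1$ by entries of norm at most $1/p$.}
\end{equation}
Indeed, at radius $t_0$ choose among the $m_i$ a basis of the module they span over the valuation ring of $K_{t_0}$. Then apply a power of $\varphi$.

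The comparison isomorphism
\[
\tR^{(0,s]}\otimes_{\cR^{(0,s]}}D_x^{(0,s]}\cong\tR^{(0,s]}\otimes_{\Q_p}V
\]
holds for small $s$. Applying $\varphi^{-1}$, it holds for all $s\leq t_0$. The sup norm in a basis of $T$ thus gives a $\Gal_L$-invariant norm $\|\cdot\|$ on $\Lambda_t\otimes D_x^{[t,t]}$, and likewise on its exterior square. By (R3) we obtain norms on the $K_t$-vector spaces $D_t$ and $\wedge^2D_t$. For these norms $\gamma$ and $\varphi:D_t\to D_{t/p}$ are isometries. Put
\[
\beta(t)=\inf\ \|d_1\|\,\|d_2\|\big/\|d_1\wedge d_2\|,
\]
where the infimum is over all bases of $D_t$.

Number the basis in (\ref{eq:small}) so that $\|e_1\|\leq\|e_2\|$. Let $\lambda$ be the coordinate along $e_1$, and put $\Delta=\inf_{z\in K_t}\|e_1+ze_2\|$. In this infimum we may restrict to $|z|\leq1$. The distance from a vector $d$ to the line $K_te_2$ is $|\lambda(d)|\Delta$, so $|\lambda(d)|\Delta\leq\|d\|$. If $d_1\wedge d_2=u\,e_1\wedge e_2$, then $ue_2=\lambda(d_1)d_2-\lambda(d_2)d_1$, and so $|u|\,\Delta\|e_2\|\leq\|d_1\|\|d_2\|$. Hence
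\begin{equation}\label{eq:beta}
\beta(t)=\Delta\,\|e_2\|\big/\|e_1\wedge e_2\|.
\end{equation}

\emph{Step 1: $\beta(t_1)<p^2$.} Put $e_i'=\varphi(e_i)$. Take $z\in K_{t/p}$ with $|z|\leq1$, and put $\kappa=\|e_1'+ze_2'\|/\|e_2'\|$. Write $\gamma e_i'=u_{1i}e_1'+u_{2i}e_2'$; the $u_{ki}$ lie in $\varphi(K_t)$. Then
\[
\gamma(e_1'+ze_2')=(u_{11}+u_{12}\gamma z)\big(e_1'+\mu(\gamma z)e_2'\big),\qquad\text{where }\ \mu(y)=\frac{u_{21}+u_{22}y}{u_{11}+u_{12}y}.
\]
The scalar factor has norm $1$ and $\gamma$ is an isometry. Subtracting $e_1'+ze_2'$ from the second factor therefore gives $|\mu(\gamma z)-z|\leq\kappa$.

Write $z=z_0+z'$ with $z_0=\varphi(w)$ and $z'\in K'$, as in Lemma \ref{lem:est}(3). Then $|z_0|\leq C_t$. By (\ref{eq:small}), the difference quotients of $\mu$ on the disc $|y|\leq C_t$ are within $C_t/p$ of $1$. So
\[
\mu(\gamma z)-z=\big(\mu(\gamma z_0)-z_0\big)+(\gamma-1)z'+\eta,\qquad|\eta|\leq C_t|z'|/p.
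\]
The first term on the right lies in $\varphi(K_t)$. Projecting to $K'$, we find
\[
|z'|\leq C_t|(\gamma-1)z'|\leq\max\big(C_t^2\kappa,\ C_t^3|z'|/p\big).
\]
As $C_t^3<p$, this forces $|z'|\leq C_t^2\kappa$. Consequently
\[
\|e_1+we_2\|=\|e_1'+z_0e_2'\|\leq C_t^2\|e_1'+ze_2'\|,
\]
and (\ref{eq:beta}) gives $\beta(t)\leq C_t^2\beta(t/p)$.

By the overconvergence theorem \cite{CC}, the integral $(\varphi,\Gamma)$-module of $T$ has a basis related to a basis of $T$ by an invertible matrix over the overconvergent part of $W(C)\otimes\co_{E'}$. Using this basis and (R1), we get $\limsup_{t\to0}\beta(t)\leq1$. Therefore
\[
\beta(t_1)\leq\prod_{i\geq0}C_{t_1/p^i}^2\leq C_{t_1}^4<p^2.
\]
From now on $t=t_1$.

\emph{Step 2: $\|(\gamma-1)^2d\|\leq p^{-t}\|d\|$ for $d\in D_t$.} Write $d=y_1e_1+y_2e_2$. We have $|y_1|\Delta\leq\|d\|$. We also have $|y_2|\Delta\leq\|d\|$, because $\Delta\leq\|e_1\|\leq\|e_2\|$. By (\ref{eq:small}) and Lemma \ref{lem:est}(2),
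\[
|\lambda((\gamma-1)d)|\leq p^{-t}\max(|y_1|,|y_2|).
\]
So $(\gamma-1)d$ is at distance at most $p^{-t}\|d\|$ from $K_te_2$. The same two facts show that $\gamma-1$ has norm at most $p^{-t}$ on $K_te_2$. It has norm at most $1$ on $D_t$, and the claim follows.

\emph{Step 3: bounded generators.} For $v\in T$ and any $j$, put $g_{v,j}=(\ell_j\otimes1)(v)\in D_x^{(0,t]}$. We claim that $\|g_{v,j}\|\leq p^3$ for every $\iota$.

By Step 1 there is a basis $d_1,d_2$ of $D_t$, contained in $D_x^{[t,t]}$, with $\|d_1\|\|d_2\|\leq p^2\|d_1\wedge d_2\|$. For some non-zero $q\in\cR^{[t,t]}\otimes_{L'}E'$ we can write $qv=a_1d_1+a_2d_2$ with $a_i\in\Lambda_t$. Then $a_1\,d_1\wedge d_2=qv\wedge d_2$. The element $d_1\wedge d_2$ is fixed by $H$, so it has the same norm in every factor of $\Lambda_t$. Hence $|a_1|\,\|d_1\wedge d_2\|\leq|q|\,\|d_2\|$, which gives $|a_1|\,\|d_1\|\leq p^2|q|$. The same holds for $a_2$. Since
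\[
q\,g_{v,j}=\ell_j(a_1)d_1+\ell_j(a_2)d_2,
\]
the claim follows from Lemma \ref{lem:est}(1).

\emph{Step 4: reduction modulo $p$.} We may also compute $g_{v,j}$ near $0$, in the overconvergent integral basis used in Step 1. This shows that it is an overconvergent element of the integral $(\varphi,\Gamma)$-module of $T$. It also shows that the reductions $\overline g_{v,j}\in D(T/p)$ satisfy
\begin{equation}\label{eq:span}
\overline v=\sum_jb_j\,\overline g_{v,j}\quad\text{in }C\otimes T/p.
\end{equation}
The ring $\co_{E'}$ has an orthogonal $\Z_p$-basis whose elements have norms in $(1/p,1]$. So (R1) and Steps 2 and 3 give, for all $N\geq0$,
\[
\big|(\gamma-1)^{2N}\overline g_{v,j}\big|^t\leq p^{4-Nt}.
\]
Modulo $p$ we have $\gamma^{p^a}-1=(\gamma-1)^{p^a}$. Hence there are $m$ and $a$, independent of $(x,T)$, such that $\gamma':=\gamma^{p^a}$ is small and
\[
|\overline g_{v,j}|\leq|\bpi|^{-m},\qquad|(\gamma'-1)\overline g_{v,j}|\leq|\bpi|.
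\]
Let $\fM\subset D^+(T/p)$ be spanned by the $\bpi^m\overline g_{v,j}$. By (\ref{eq:span}), $\co_C\fM$ contains $\bpi^m(\co_C\otimes T/p)$. In particular $\bpi^m(\gamma'-1)\overline g_{v,j}\in\bpi\fM$. Since $\gamma'-1$ raises the valuation on $\mathbf E$, we conclude that $(\gamma'-1)\fM\subset\bpi\fM$. So $T/p$ has level $(m,\gamma')$.
\end{proof}

\subsection{Deformations of bounded level}
Let $R_{m,\gamma}$ be the quotient of $R$ by the intersection of all open ideals $I\ni\varpi_E$ such that $(R/I)^2$ has level $(m,\gamma)$. Let $S$ be a local $k_E$-algebra of finite cardinality. By the stability properties of the level, a local map $R\to S$ factors through $R_{m,\gamma}$ if and only if $S^2$ has level $(m,\gamma)$.

\begin{proposition}\label{prop:dim}
There are $f_1,\dots,f_{d+4}\in\fm_R$ such that $R_{m,\gamma}/(f_1,\dots,f_{d+4})$ is Artinian for every $(m,\gamma)$.
\end{proposition}
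\begin{proof}
Let $\cX$ be the Emerton--Gee stack of rank $2$. Its points with values in a $k_E$-algebra $S$ are the projective \'etale $(\varphi,\Gamma)$-modules of rank $2$ over $(k'\otimes S)((\bpi))$, with $\Gamma$ acting continuously for the $\bpi$-adic topology. The reduced substack $\cX_{\rm red}$ is algebraic of finite type and of dimension $d$ \cite[Thm.~6.5.1]{EG}. The morphism $\Spf R\to\cX$ is versal, with fibres given by the completion of $\GL_2$ \cite[Prop.~3.6.3]{EG}. So the preimage of $\cX_{\rm red}$ is $\Spf R^{\rm alg}$, for a quotient $R^{\rm alg}$ of $R$ of dimension $d+4$. Let the $f_i$ lift a system of parameters of $R^{\rm alg}$.

It suffices to show that $\Spec R_{m,\gamma}\subset\Spec R^{\rm alg}$ as sets. The punctured spectrum is Jacobson, so we need only show that every local map $R_{m,\gamma}\to S=\F[[u]]$, with $\F$ finite, factors through $R^{\rm alg}$.

Put $M_i=(S/u^i)^2$, which has level $(m,\gamma)$, and $\fN=\varprojlim D^+(M_i)$. A lattice as in the definition of the level lies between $\bpi^mD^+(M_i)$ and $D^+(M_i)$. This has two consequences. First,
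\begin{equation}\label{eq:cont}
(\gamma-1)^N\fN\subset\bpi^{N-m}\fN\quad\text{for all }N.
\end{equation}
Second, the image of $D^+(M_j)$ in $D^+(M_i)$ contains $\bpi^mD^+(M_i)$ for all $j\geq i$. By compactness, so does the image of $\fN$.

As $D^+$ is left exact, $\fN$ is $u$-torsion free and $u$-adically complete, and $\fN/u^i$ injects into $D^+(M_i)$. Thus $\fN/u^i$ is a lattice in $D(M_i)$, and $\fN$ is free of rank $2$ over $(k'\otimes S)[[\bpi]]$. Moreover $\co_C\cdot(\fN/u^i)$ contains $\bpi^{2m}(\co_C\otimes M_i)$. Applying $\varphi$, we see that $\bpi^{2pm}$ kills the cokernel of $\varphi^*\fN\to\fN$ modulo every $u^i$. It therefore kills the cokernel itself.

So $\fN[1/\bpi]$ is \'etale, and the action of $\Gamma$ is continuous by (\ref{eq:cont}). We obtain a morphism $\Spec S\to\cX$ which induces $M_i$ over $S/u^i$. It factors through $\cX_{\rm red}$ because $S$ is reduced. Hence each map $R\to S/u^i$ factors through $R^{\rm alg}$.
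\end{proof}

\section{Eigenvarieties}
\subsection{Finiteness over weight space}
Fix $f_1,\dots,f_{d+4}$ as in Proposition \ref{prop:dim}.

\begin{theorem}\label{thm:finite}
The morphism $\omega:X\to\bU^{d+4}\times\cW\times\bG_m$ which sends $(r,\delta)$ to $\big((f_i(r))_i,\delta|_{(\co_L^\times)^2},\delta_1(\varpi)^{-1}\big)$ is finite.
\end{theorem}
\begin{proof}
Let $\Omega$ be an affinoid open of the target. On $X$ we have $|\delta_1\delta_2(\varpi)|=1$. So the characters occurring in $\omega^{-1}(\Omega)$ lie in an affinoid open $\mathrm{Sp}\,A_0$ of $\cT$. Let $c_1,\dots,c_k$ generate the $A_0$-module $H^1(\cR_{A_0}(\delta_1/\delta_2))$. Over $A=A_0\langle z_1,\dots,z_k\rangle$, let $D$ be the extension of $\cR_A(\delta_2)$ by $\cR_A(\delta_1)$ with class $\sum z_ic_i$.

At a regular $\delta$ the $c_i$ span $H^1$, since $H^2$ vanishes there. Rescaling an extension class does not change the middle term. So for every $(r,\delta)\in U\cap\omega^{-1}(\Omega)$, the module $D_{\rm rig}(r)$ is a fibre of $D$. By Theorem \ref{thm:bound}, there is a single pair $(m,\gamma)$ such that all these maps $r:R\to\co_{E'}$ factor through $R_{m,\gamma}$ modulo $\varpi_E$.

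By Proposition \ref{prop:dim}, some power $\fm_R^N$ lies in $(f_1,\dots,f_{d+4})+\ker(R\to R_{m,\gamma})$. For these $r$ and all $g\in\fm_R$ we get
\[
|g(r)|^N\leq\max\big(|\varpi_E|,|f_1(r)|,\dots,|f_{d+4}(r)|\big).
\]
Over $\Omega$ the right side is bounded by a constant less than $1$. By (T1) the same bound holds on all of $\omega^{-1}(\Omega)$.

Since $\delta_2=\delta_1^{-1}\det r$, the space $\omega^{-1}(\Omega)$ is closed in $\fX\times\Omega$. We have just shown that it lies in $\fX_0\times\Omega$ for a relatively compact affinoid $\fX_0\subset\fX$. So it is affinoid and proper over $\Omega$, hence finite.
\end{proof}

\subsection{Points of weight two}
We say that $\delta$ has \emph{weight two} if the restrictions of $\delta_1$ and $\delta_2\varepsilon$ to $\co_L^\times$ are \emph{distinct} characters of finite order. For such $\delta$ and for $J\subset\Sigma_L$, put
\[
\delta^J=\Big(\delta_1\prod_{\sigma\in J}\sigma^{-1},\ \delta_2\prod_{\sigma\in J}\sigma\Big).
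\]
Every $\delta^J$ is regular, and (T3) applies to $\delta$.

\begin{proposition}\label{prop:two}
If an irreducible component $Y$ of $X$ has a point of slope less than $\nu$, then it has a point of weight two and of slope less than $\nu$.
\end{proposition}
\begin{proof}
Let $u_1,\dots,u_d$ be a $\Z_p$-basis of a complement to the torsion subgroup of $\co_L^\times$. The functions $\delta_1(u_i)-1$ and $(\delta_2\varepsilon)(u_i)-1$ identify each component of $\cW$ with $\bU^{2d}$. Put $N=3d+4$. By Theorem \ref{thm:finite} and (T1), $Z=\omega(Y)$ is a closed hypersurface of $\bU^N\times\bG_m$. Slopes are non-negative, so the last coordinate satisfies $|z|\geq1$ on $Z$. Thus $Z$ is closed in $\bU^N\times\mathbb A^1$.

Tate algebras are factorial. So on each closed polydisc $P\times\{|z|\leq a\}$, the hypersurface $Z$ has a reduced equation equal to $1$ along $z=0$. Two such equations differ by a unit $1+\sum_{n\geq1}w_nz^n$ with $|w_n|_P<a^{-n}$. As the polydiscs grow, these equations therefore converge to a global equation
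\[
\Phi(b,z)=1+\sum_{n\geq1}a_n(b)z^n
\]
of $Z$. For each $b$ the series $\Phi(b,\cdot)$ has no zero in $|z|<1$, so $|a_n(b)|\leq1$. Hence $a_n\in\co_E[[b_1,\dots,b_N]]$.

By the theory of Newton polygons, $Y$ has a point of slope less than $\nu$ above $b$ if and only if $\mathrm{val}(a_n(b))<n\nu$ for some $n$. By hypothesis, then, some $a_n$ equals $\varpi_E^k\,a$, where $\mathrm{val}(\varpi_E^k)<n\nu$ and $a$ has non-zero reduction $\overline a\in k_E[[b_1,\dots,b_N]]$.

Let $b^{\alpha}$ be the lexicographically least monomial of $\overline a$. Take $b_i=\zeta_i-1$, where the $\zeta_i$ are $p$-power roots of unity of strictly increasing orders such that $\mathrm{val}(b_i)>|\alpha|\,\mathrm{val}(b_{i+1})$. Then $b^\alpha$ has strictly smaller valuation than every other monomial of $\overline a$. If $\zeta_1$ has large order, $\mathrm{val}(a(b))$ equals $\mathrm{val}(b^\alpha)$ and is as small as we like. So we can arrange that $\mathrm{val}(a_n(b))<n\nu$. Every point above this $b$ has weight two.
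\end{proof}

\begin{corollary}\label{cor:crit}
Let $\cA$ be a union of irreducible components of $X$. Suppose that
\begin{enumerate}
\item[(a)] $\cA$ contains every point of $U$ of weight two;
\item[(b)] if $(r,\delta)\in X$ has weight two and $(r,\delta^J)\in\cA$ for some $J$, then $(r,\delta)\in\cA$.
\end{enumerate}
Then $\cA=X$.
\end{corollary}
\begin{proof}
Suppose not. Let $\nu\geq0$ be the infimum of the slopes on the components not contained in $\cA$. By Proposition \ref{prop:two}, one of these components has a point $(r,\delta)$ of weight two and slope less than $\nu+1$. By (T3) no other component passes through this point, so $(r,\delta)\notin\cA$.

The Sen weights of $r$ are $\{0,-1\}$ at every embedding. So (T2) shows that $(r,\delta^J)\in U$ for some $J$, and $J\neq\emptyset$ by (a). The slope of $(r,\delta^J)$ is less than $\nu+1-|J|\leq\nu$. Hence $(r,\delta^J)\in\cA$, which contradicts (b).
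\end{proof}

The parameter of a non-critical semi-stable non-crystalline representation is not regular, so we need one more lemma.

\begin{lemma}\label{lem:special}
If $\delta$ is a parameter of $r\in\fX$ and $\delta_1/\delta_2$ is not algebraic, then $(r,\delta)\in X$.
\end{lemma}
\begin{proof}
On a neighbourhood $\cT'$ of $\delta$, the cohomology of $\cR(\delta_1/\delta_2)$ is computed by a complex $\co^a\to\co^b$ in degrees $1$ and $2$, with $b\leq1$. The cocycles form a subspace $P\subset\cT'\times\mathbb A^a$ defined by at most one equation. It carries an extension which specializes to $D_{\rm rig}(r)$ at some point $x$. The non-regular characters have codimension $d+1\geq2$ in $\cT$, so the points with regular character are dense in $P$.

A family of $(\varphi,\Gamma)$-modules which is \'etale at a point comes from a family of Galois representations near that point \cite[Thm.~0.2]{KL}. On a small neighbourhood of $x$, we may choose a basis in which this family extends $r$ and lifts $\overline r$. The resulting map to $\fX\times\cT$ sends a dense subset into $U$. It therefore sends $x$ into $X$.
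\end{proof}

\subsection{Patched eigenvarieties}\label{sec:patch}
We work in the setting of \cite[\S\S2.4, 3.2]{BHS1}, with $n=2$ and $p>2$. Let $M/M^+$ be a CM extension, unramified at all finite places, with $[M^+:\Q]$ even and $\zeta_p\notin M$. Let $G/M^+$ be a definite unitary group in two variables which is quasi-split at all finite places. Let $S$ be a finite set of places of $M^+$ which split in $M$, containing those above $p$; we choose a place of $M$ above each. Let $U^p$ be a sufficiently small level, hyperspecial outside $S$ and contained in an Iwahori subgroup at each $v\in S$ prime to $p$.

Let $\brho:\Gal_M\to\GL_2(k_E)$ be polarized with multiplier $\varepsilon^{-1}$ and unramified outside $S$. Assume that $\brho(\Gal_{M(\zeta_p)})$ is adequate, and that $\brho$ has an automorphic lift which is potentially diagonalizable above $p$. Let $\fX^p$ be the product of the reduced framed deformation spaces at the places $v\in S$ prime to $p$. Fix a geometrically irreducible component $\mathfrak C$ of $\fX^p$ on which inertia acts unipotently.

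Patching gives a ring $R_\infty$ with generic fibre $\fX_\infty=\fX^p\times\prod_{v|p}\fX_v\times\bU^g$. It also gives a Banach representation $\Pi_\infty$ of $\prod_{v|p}\GL_2(M_v^+)$ with a commuting action of $R_\infty$. Write $\Pi_x$ for the eigenspace at $x\in\fX_\infty$. The patched eigenvariety $X_\infty$ is the set of $(x,(\delta_v))$ such that $\bigotimes_v(\delta_{v,1}\otimes\delta_{v,2}\varepsilon)$, twisted by the modulus character, occurs in the Jacquet--Emerton module of $\Pi_x^{\rm an}$. We quote the following results.
\begin{itemize}
\item[(P1)] The dual of $\Pi_\infty$ is finitely generated over $R_\infty[[K]][1/p]$ for $K$ compact open. A polarized lift $\rho$ unramified outside $S$ defines a point $x_\rho$, and $\Pi_{x_\rho}$ is the $\rho$-eigenspace in the $p$-adic automorphic forms on $G$ of level $U^p$ \cite[Thm.~3.5]{BHS1}.
\item[(P2)] $X_\infty$ is a union of irreducible components of $\fX^p\times\prod_{v|p}X(\brho_v)\times\bU^g$ \cite[Thm.~3.21]{BHS1}.
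\item[(P3)] Suppose that $\delta_v$ has weight two. If a point lies in $X_\infty$ after $\delta_v$ is replaced by $\delta_v^J$, then it lies in $X_\infty$. This is a case of the theorem on strongly linked characters \cite[Thm.~5.5]{BHS2}.
\item[(P4)] For each $v|p$, fix an inertial type given by two distinct smooth characters of $\co_{M_v^+}^\times$. Consider the locus in $\fX_\infty$ which is potentially crystalline of these types and of weights $\{0,-1\}$. The points $x$ of this locus for which $\Pi_x$ contains the smooth principal series attached to $(x_v)_{v|p}$ form a union of its irreducible components. This is \cite[Lems.~4.17, 4.18]{CEG}, whose proofs apply unchanged to several places.
\item[(P5)] Let $r_v$ be a lift of $\brho_v$ for each $v\in S$, regular and potentially diagonalizable if $v|p$. There is an automorphic polarized lift $\rho'$, unramified outside $S$, such that $\rho'_v$ and $r_v$ lie on a common component for every $v\in S$. For $v|p$ this means a component of the potentially crystalline deformation space (\cite[Thm.~4.4.1]{BLGGT}, \cite[Thm.~A.4.1]{BLGG}).
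\end{itemize}

\begin{theorem}\label{thm:all}
$X_\infty$ contains $\mathfrak C\times\prod_{v|p}X(\brho_v)\times\bU^g$.
\end{theorem}
\begin{proof}
Let $y\in\mathfrak C$ be a smooth point of $\fX^p$, and let $u\in\bU^g$. By density, it suffices to prove that
\begin{equation}\label{eq:in}
\big(y,(r_v,\delta_v)_v,u\big)\in X_\infty
\end{equation}
whenever $(r_v,\delta_v)\in U(\brho_v)$ for all $v$. We argue by induction on the number of places at which $\delta_v$ does not have weight two.

Suppose there are none. All the weights of $\delta_{v,1}/\delta_{v,2}$ equal $1$, so $r_v$ is de Rham. Its inertial characters are distinct, so it is potentially crystalline. It is thus potentially Barsotti--Tate up to twist, and hence potentially diagonalizable \cite[Lem.~4.4.1]{GK}.

Apply (P5) to $y$ and the $r_v$. The automorphic representation attached to $\rho'$ has Iwahori-fixed vectors at the places of $S$ prime to $p$. So it descends to $G$ with level $U^p$, and $x_{\rho'}$ belongs to the union of components in (P4). Its local factors are generic. Hence $x_{\rho'}$ is a smooth point of the locus in (P4), by \cite[Lem.~1.3.2]{BLGGT} and \cite[Thm.~3.3.8]{Ki1}. The unique component through it contains $x=(y,(r_v),u)$. So $\Pi_x$ contains the principal series attached to $(r_v)$, and its Jacquet module gives (\ref{eq:in}).

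For the inductive step, take a place $w$ at which $\delta_w$ does not have weight two. Keep all the other coordinates fixed, and enlarge $E$ so that they are rational. They form a smooth point of the product of the other factors, by (T1). So (P2) shows that the set $\cA$ of points of $X(\brho_w)$ for which (\ref{eq:in}) holds is a union of irreducible components. It satisfies condition (a) of Corollary \ref{cor:crit} by induction, and condition (b) by (P3). Hence $\cA=X(\brho_w)$.
\end{proof}

\section{Classicality and local-global compatibility}
\subsection{Modularity}\label{sec:mod}
Call a regular semi-stable representation of $\Gal_L$ \emph{good} if the linearized Frobenius on $D_{\rm st}$ has distinct eigenvalues and no Hodge line is an eigenline. A $(\varphi,N)$-stable line then gives a parameter $\delta$ with three properties: each $\delta_i$ is an unramified twist of an algebraic character; $\wt_\sigma\delta_1>\wt_\sigma\delta_2$ for all $\sigma$; and $\delta_1/\delta_2$ is not algebraic.

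\begin{lemma}\label{lem:good}
Every regular semi-stable $r\in\fX$ lies in the Zariski closure, in $\Spec R[1/p]$, of the good lifts with the same Hodge--Tate weights.
\end{lemma}
\begin{proof}
The semi-stable lifts with these weights form a closed subscheme carrying a family of filtered $(\varphi,N)$-modules \cite[\S\S2.5, 2.6]{Ki1}. The good locus is open in it. We can deform $D_{\rm st}(r)$ over $E[[u]]$ so that both conditions hold over $E((u))$: move the Hodge lines, and also move $\varphi$ if $N=0$. Modulo $u^i$ this deformation is a successive extension of copies of $D_{\rm st}(r)$, so it is admissible. It therefore defines an $E[[u]]$-point of the semi-stable locus, centred at $r$, whose generic point is good. The lemma follows since $R[1/p]$ is Jacobson.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first make the usual reductions. Modularity may be checked after a twist and a solvable CM base change which preserves irreducibility \cite[Lem.~2.2.2]{BLGGT}. The representation $\rho$ is totally odd, since $\brho$ is modular and $p>2$. So over a CM extension $M$ it has an algebraic twist which is polarized with multiplier $\varepsilon^{-1}$ \cite[Lem.~A.2.5]{BLGGT}. After a solvable base change, $\brho$ has a modular lift which is potentially Barsotti--Tate \cite[\S3.1]{Ki2}, hence potentially diagonalizable.

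We choose $M/F$ solvable, linearly disjoint from $\overline F^{\ker\brho}(\zeta_p)$, and with suitable completions at finitely many places. We may then assume that we are in the setting of \S\ref{sec:patch}. We may also assume that $\rho$ is a polarized lift which is unramified outside $S$, semi-stable above $p$ and unipotently ramified elsewhere. Let $\mathfrak C$ be a component of $\fX^p$ containing the point defined by $\rho$.

Let $W$ be the algebraic representation corresponding to the Hodge--Tate weights of $\rho$, and let $I$ be the product of the Iwahori subgroups above $p$. By (P1), the dual of $\Hom_I(W,\Pi_\infty)$ is a finite $R_\infty[1/p]$-module. Its support
\[
Z=\{x:\Hom_I(W,\Pi_x)\neq0\}
\]
is therefore Zariski closed.

Let $x=(y,(r_v),u)$, where $y\in\mathfrak C$ and each $r_v$ is good with the weights of $\rho_v$. Let $\delta_v$ be a parameter of $r_v$ as above. By Lemma \ref{lem:special} and Theorem \ref{thm:all}, $(x,(\delta_v))\in X_\infty$. Let $e\in\Pi_x^{\rm an}$ be a corresponding eigenvector. It is a highest weight vector with the highest weight of $W$.

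We claim that $e$ is locally algebraic; the argument is the usual one with companion points (cf. \cite[\S3.2]{Di1}). Fix $v$ and $\sigma$, and put $k=\wt_\sigma(\delta_{v,1}/\delta_{v,2})>0$. Suppose that the $k$-th power of the lowering operator at $\sigma$ does not kill $e$. It then produces a point of $X_\infty$ with $\delta_{v,1}\sigma^{-k}$ in place of $\delta_{v,1}$. By (P2) and (T2), there is a non-zero map $\cR(\delta_{v,1}\sigma^{-k})\to D_{\rm rig}(r_v)$. This is impossible, because $H^0$ vanishes for both $\sigma^k$ and $\sigma^k\delta_{v,2}/\delta_{v,1}$. So $e$ generates a copy of $W$ under the Lie algebra $\mathfrak g$, as claimed.

The admissible smooth representation $\Hom_{\mathfrak g}(W,\Pi_x^{\rm an})$ thus has an unramified character in its Jacquet module. So it has a non-zero $I$-fixed vector, and $x\in Z$. By Lemma \ref{lem:good}, $x_\rho$ is in the closure of the set of such $x$. Hence $x_\rho\in Z$. By (P1), $\rho$ comes from a classical automorphic form on $G$ of weight $W$, and we conclude by base change and descent.
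\end{proof}

\subsection{Local-global compatibility}
We return to the field $F$, the algebra $B$ and the level $K^p$ of the introduction.

\begin{theorem}\label{thm:lg}
Assume that $p>2$, that $\brho(\Gal_{F(\zeta_p)})$ is adequate, that $\hPi(\rho)\neq0$, and that $\rho_\wp$ is regular de Rham.
\begin{enumerate}
\item Condition (\ref{cl}) holds at the same tame level $K^p$. In particular $\hPi(\rho)$ has non-zero locally algebraic vectors.
\item If $\rho_\wp$ is semi-stable non-crystalline and non-critical, there is a continuous $\GL_2(F_\wp)$-equivariant injection $\Sigma(\rho_\wp)\hookrightarrow\hPi(\rho)_{\Q_p\text{-}\mathrm{an}}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The integral cohomology of a curve is torsion free. So the classes of finite level with constant coefficients are dense in $\widetilde H^1(K^p,E)$, and $\mathcal H^p$ acts semisimply on them. Let $\mathbb T$ be the completed Hecke algebra of level $K^p$, localized at $\brho$. It is Noetherian and carries a lift of $\brho$. By the density just noted, the points coming from automorphic representations of $B^\times$ with $K^p$-fixed vectors are Zariski dense in $\Spec\mathbb T$. As $\hPi(\rho)\neq0$, the representation $\rho$ defines a point of $\mathbb T$. In particular $\brho$ is modular. By Theorem \ref{thm:B}, $\rho$ is attached to a regular algebraic cuspidal representation $\tau$ of $\GL_2/F$.

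It remains to control the level. Choose a geometrically irreducible component of $\Spec\mathbb T[1/p]$ through $\rho$, and on it a classical point $\rho'$ as above. Let $\tau'$ be the corresponding cuspidal representation of $\GL_2/F$. For $\mathfrak l\nmid p$, the representations $\rho_{\mathfrak l}$ and $\rho'_{\mathfrak l}$ lie on a common component of the local framed deformation space. Both correspond to generic representations, by \cite{Ca}. So neither lies on any other component, and they have isomorphic restrictions to inertia, monodromy included \cite[Lems.~1.3.2, 1.3.4]{BLGGT}.

Thus $\tau_{\mathfrak l}$ and $\tau'_{\mathfrak l}$ are either discrete series which differ by an unramified twist, or irreducible principal series whose inducing characters agree on units. It follows that $\tau$ transfers to $B^\times$, as $\tau'$ does, and that the prime-to-$p$ parts of the two transfers have isomorphic restrictions to $K^p$. So the transfer of $\tau$ has non-zero $K^p$-fixed vectors. Condition (\ref{cl}) now follows from the description of the cohomology of Shimura curves in \cite[\S2]{Ca}.

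(2) Adequacy implies that $\brho$ is absolutely irreducible. By (1), all the hypotheses of \cite[Thm.~0.1]{Di1}, recalled in the introduction, are satisfied.
\end{proof}

In the same way, part (1) removes (\ref{cl}) from the results of \cite{Di2} on critical semi-stable representations, under our hypotheses on $p$ and $\brho$.

\begin{thebibliography}{99}
\bibitem{BLGG} Barnet-Lamb T., Gee T., Geraghty D., \emph{Serre weights for rank two unitary groups}, Math. Ann. 356 (2013).
\bibitem{BLGGT} Barnet-Lamb T., Gee T., Geraghty D., Taylor R., \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem{Bel} Bellovin R., \emph{Modularity of trianguline Galois representations}, Forum Math. Sigma 12 (2024).
\bibitem{Ber} Berger L., \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
\bibitem{Br} Breuil C., \emph{S\'erie sp\'eciale $p$-adique et cohomologie \'etale compl\'et\'ee}, Ast\'erisque 331 (2010).
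\bibitem{BHS1} Breuil C., Hellmann E., Schraen B., \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
\bibitem{BHS2} Breuil C., Hellmann E., Schraen B., \emph{Smoothness and classicality on eigenvarieties}, Invent. Math. 209 (2017).
\bibitem{BHS3} Breuil C., Hellmann E., Schraen B., \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).
\bibitem{CEG} Caraiani A., Emerton M., Gee T., Geraghty D., Pa\v{s}k\=unas V., Shin S.~W., \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).
\bibitem{Ca} Carayol H., \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'ENS 19 (1986).
\bibitem{CC} Cherbonnier F., Colmez P., \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).
\bibitem{CM} Coleman R., Mazur B., \emph{The eigencurve}, London Math. Soc. Lecture Note Ser. 254 (1998).
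\bibitem{Di1} Ding Y., \emph{$\cL$-invariants and local-global compatibility for the group $\GL_2/F$}, Forum Math. Sigma 4 (2016); numbering as in the arXiv version.
\bibitem{Di2} Ding Y., \emph{$\cL$-invariants, partially de Rham families, and local-global compatibility}, Ann. Inst. Fourier 67 (2017); arXiv:1508.07420.
\bibitem{EG} Emerton M., Gee T., \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215 (2023).
\bibitem{FF} Fargues L., Fontaine J.-M., \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem{GK} Gee T., Kisin M., \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).
\bibitem{GR} Gehrmann L., Rosso G., \emph{Big principal series, $p$-adic families and $\cL$-invariants}, arXiv:2005.12799.
\bibitem{Ji} Jiang Y., \emph{Classicality for Hilbert modular forms}, preprint.
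\bibitem{JN} Johansson C., Newton J., \emph{Parallel weight 2 points on Hilbert modular eigenvarieties and the parity conjecture}, Forum Math. Sigma 7 (2019).
\bibitem{Ke} Kedlaya K., \emph{Slope filtrations revisited}, Doc. Math. 10 (2005).
\bibitem{KL} Kedlaya K., Liu R., \emph{On families of $(\varphi,\Gamma)$-modules}, Algebra Number Theory 4 (2010).
\bibitem{KPX} Kedlaya K., Pottharst J., Xiao L., \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem{Ki1} Kisin M., \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem{Ki2} Kisin M., \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).
\bibitem{Ki3} Kisin M., \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. 22 (2009).
\bibitem{Ma} Matsumoto K., \emph{On the classicality theorem and its applications to the automorphy lifting theorem and the Breuil--M\'ezard conjecture in some $\GL_2(\Q_{p^2})$ cases}, preprint.
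\bibitem{NT} Newton J., Thorne J., \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).
\bibitem{Pan} Pan L., \emph{On locally analytic vectors of the completed cohomology of modular curves II}, arXiv:2209.06366.
\bibitem{QS} Qiu T., Su B., \emph{Locally analytic vectors in the completed cohomology of unitary Shimura curves}, arXiv:2505.10290.
\bibitem{Sch} Schraen B., \emph{Repr\'esentations $p$-adiques de $\GL_2(L)$ et cat\'egories d\'eriv\'ees}, Israel J. Math. 176 (2010).
\bibitem{Tu} Tung S.-N., \emph{On the automorphy of 2-dimensional potentially semistable deformations of $G_{\Q_p}$}, Algebra Number Theory 15 (2021).
\end{thebibliography}
\end{document}
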